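\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dg}{^{\mathrm d}}
\newcommand{\od}{^{\mathrm o}}
\newcommand{\w}{\mathsf w}
\newcommand{\bb}{\mathsf b}
\newcommand{\cc}{\mathsf c}
\newcommand{\dd}{\mathsf d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
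\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title[Breakdown of wave turbulence for NLS]{Breakdown of the wave turbulence description of the nonlinear Schr\"odinger equation on generic rectangular tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic nonlinear Schr\"odinger equation with random data on a generic rectangular torus of size $L$. The wave kinetic equation was conjectured to describe it whenever the kinetic time $\tau$ satisfies $1\ll\tau\ll L^d$, and this is known for $\tau\lesssim L^2$. We prove that, in dimension $d\ge9$, the conjecture fails once $\tau$ exceeds $L^2$ by a small power. For a suitable smooth spectrum, an instability driven jointly by exact resonances and collisions changes the expected spectrum by order one in a time $o(\tau)$.
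\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The kinetic equation}
The homogeneous wave kinetic equation rests on the premise that a weakly nonlinear random field stays spatially homogeneous. We show that the dynamics can destroy this property well before the kinetic time, in a regime where the kinetic description was expected to hold.

The setting is that of Buckmaster, Germain, Hani and Shatah \cite{BGHS}:
\begin{equation}\tag{NLS}\label{NLS}
i\partial_tu-\Delta_\beta u=-\lambda^2|u|^2u\quad\text{on }(\R/L\Z)^d,\qquad \Delta_\beta=\frac1{2\pi}\sum_j\beta_j\partial_j^2,\quad\beta\in[1,2]^d.
\end{equation}
With $\e(x)=e^{2\pi ix}$, $\Z_L=L^{-1}\Z$ and $Q(k)=\sum\beta_jk_j^2$, write
\[
u=L^{-d}\sum_{k\in\Z_L^d}a_k(t)\,\e(k\cdot x+tQ(k)),\qquad a_k(0)=g_k=\sqrt{\phi(k)}\,\xi_k .
\]
The $\xi_k$ are independent, and either all uniform on the unit circle or all standard complex Gaussians. The strength of the nonlinearity and the kinetic time are
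\[
\alpha=\lambda^2L^{-d}=L^{-\gamma},\qquad\tau=\tfrac12\alpha^{-2}.
\]
The four waves $k$, $k+p$, $k+p+q$, $k+q$ interact with frequency $\Omega(p,q)=2\sum\beta_jp_jq_j$. The wave kinetic equation is $\partial_tn=\tau^{-1}\mathcal T(n)$, $n(0)=\phi$, where
\begin{multline*}
\mathcal T(n)(k)=\iint\delta(\Omega)\,n(k)n(k+p)n(k+p+q)n(k+q)\\
\times\Big[\frac1{n(k)}-\frac1{n(k+p)}+\frac1{n(k+p+q)}-\frac1{n(k+q)}\Big]dp\,dq .
\end{multline*}
The conjecture of \cite[\S\S1.1, 3]{BGHS} is that $\E|a_k(t)|^2$ is asymptotic to $n(t,k)$ for $t\lesssim\tau$, provided that $\Omega$ is equidistributed at scale $1/\tau$. For generic $\beta$ this means $1\ll\tau\ll L^d$, that is, $0<\gamma<d/2$. The same range is identified as admissible in \cite[\S1.3]{DH3}.

\subsection{Background}
After the equilibrium result of Lukkarinen and Spohn \cite{LS}, the first kinetic correction was obtained in \cite{BGHS} for times below $\sqrt\tau$. Collot and Germain \cite{CG1} and Deng and Hani \cite{DH1} came within $L^\epsilon$ of the kinetic time for special scalings. Deng and Hani then proved the conjecture for $0<\gamma\le1$, first for short kinetic times \cite{DH2,DH3} and then on the whole lifespan of $n$ \cite{DH4}.

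For $\gamma>1$, it is shown in \cite{DH1} that the kinetic approximation holds up to time $L^{1-\epsilon}/\alpha$, and that the tree expansion diverges absolutely beyond it. Whether cancellations restore the kinetic equation was left open there. On generic tori that are not rectangular, the expansion converges almost up to the kinetic time \cite{CG2}. What distinguishes rectangular tori is their exact resonances along the axes, see \cite{SW}.

The instability found here is an analogue of the resonant collisional flavor instability of dense neutrino gases \cite{Johns,XJWD}, whose rate is the geometric mean of a mean field frequency and a collision rate. We do not know of an earlier observation of it for \eqref{NLS}.

Several of our tools are borrowed. Iterating Gaussian concentration to control polynomials is in the spirit of \cite{AW}. Bounds on random operators by flattenings go back to \cite{HP}, and were developed for \eqref{NLS} in \cite{DNY}, together with the idea of resumming bad interactions into a random linear operator. Concentration replaces diagram estimates for the Anderson model in \cite{BDH}. The passage from linear to nonlinear instability follows Guo and Strauss \cite{GS}.

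\subsection{The difficulties of the problem}
\begin{enumerate}[(a),leftmargin=*]
\item The resonances along the axes act at the rate $\alpha/L$, which exceeds the collision rate $\alpha^2$ when $\gamma>1$. The instability appears only after the tree expansion has diverged. We resum these interactions into a rotation $V=V_1\otimes\dots\otimes V_d$ of the Fourier coefficients, and expand the others.
\item The rotation depends on the data and ends at distance of order one from the identity. The trees must be estimated in this random frame. We do so using only the Lipschitz constant and the symmetries of $V$.
\item The instability grows out of polynomially small fluctuations. All errors must therefore be small compared with the current amplitude. To reach amplitude one, the main nonlinear terms must be bounded without even a logarithmic loss.
\end{enumerate}

\subsection{The main result}
\begin{theorem}\label{main}
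Let $d\ge9$. For almost every $\beta\in[1,2]^d$ there is a nonnegative $\phi\in C_c^\infty(\R^d)$ with the following property. For every $1<\gamma\le\frac54$ there is $c_0>0$ such that, for all large integers $L$, there are a time
\[
t_*\sim L^{1/2}\alpha^{-3/2}\log L
\]
and an event $\mathcal E$ of probability $1-O(L^{-\infty})$, on which \eqref{NLS} has a smooth solution up to time $t_*$, with
\[
\max_k\big|\E\big[\mathbf 1_{\mathcal E}|a_k(t_*)|^2\big]-\phi(k)\big|\ge c_0 .
\]
\end{theorem}

Here $t_*/\tau\sim L^{-(\gamma-1)/2}\log L\to0$, so the kinetic equation predicts $n(t_*)=\phi+o(1)$. The conjecture is therefore false, and in these dimensions the interval $0<\gamma\le1$ of Deng and Hani cannot be extended. The formal argument of Section \ref{s:formal} applies for all $d\ge3$, but our error estimates need $d\ge9$ and $\gamma\le\frac54$, and we claim nothing outside this range.

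The proof has three components.
\begin{enumerate}[(1),leftmargin=*]
\item Sections \ref{s:trees} and \ref{s:coll} bound trees in a random frame, and show that the frame obeys a closed matrix system up to small errors. They use the number theory of Section \ref{s:nt}.
\item Section \ref{s:inst} proves that this system is nonlinearly unstable.
\item Section \ref{s:constr} corrects its solution to a solution of \eqref{NLS}.
\end{enumerate}

\subsection{Notations}
Put $N=L^d$. When a coordinate $j$ is singled out we write $k=(x,y)$ with $x=k_j$. A \emph{matrix} is an operator on $\ell^2(\Z_L)$, acting on one specified coordinate. Its operator norm, Hilbert--Schmidt norm, diagonal part and off-diagonal part are $|M|$, $|M|_2$, $M\dg$ and $M\od$. Functions are identified with diagonal operators, and $\circ$ is the entrywise product.

Let $\Tr_j$ be $L^{1-d}$ times the partial trace over the coordinates other than $j$. Put $\rho_j(w,w')=\Tr_j(ww'^*)$, $\rho_j(w)=\rho_j(w,w)$ and $\|w\|_{(j)}=|\rho_j(w)|^{1/2}$. Then
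\begin{equation}\label{row}
\begin{gathered}
|\rho_j(w,w')|\le\|w\|_{(j)}\|w'\|_{(j)},\qquad
|\rho_j(w,w')|_2\le L^{\frac{1-d}2}\|w\|_{\ell^2}\|w'\|_{(j)},\\
\|Mw\|_{\ell^2}\le L^{\frac{d-1}2}|M|_2\|w\|_{(j)}\quad\text{for $M$ acting on coordinate $j$.}
\end{gathered}
\end{equation}

We write $X\prec\sigma$ if $\|X\|_{L^p(\mathbb P)}\le C_{p,\epsilon}L^\epsilon\sigma$ for all $p<\infty$ and $\epsilon>0$. Such a bound passes to maxima over polynomially many indices. A probability $1-O(L^{-\infty})$ is called \emph{overwhelming}. If $X$ is a linear map from a Hilbert space into matrices, $|X|_2$ is its norm as a map into the Hilbert--Schmidt class. This applies to $DM$, the derivative of $M$ with respect to $g\in\ell^2$. Real-linear maps are complexified when needed.

\section{The general result}

\subsection{The instability parameter}
Define
\[
\Sigma(k)=\int_0^\infty\!\!\iint\e(-\ell\,\Omega)\big(2\phi(k+p+q)-\phi(k+p)\big)\phi(k+q)\,dp\,dq\,d\ell .
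\]
The inner integral is $O(\ell^{-d})$ by stationary phase. So $\Sigma$ is smooth and depends continuously on $\phi$, and the same holds for $\mathcal T(\phi)$. For each coordinate $j$ put
\begin{gather*}
m_j(x)=\int\phi(x,y)\,dy,\qquad\mu_j(x)=\int\mathcal T(\phi)(x,y)\,dy,\qquad\bb_j(x,x')=\mu_j(x)-\mu_j(x'),\\
\cc_j(x,x')=\int\big(\Sigma(x,y)+\overline{\Sigma(x',y)}\big)\big(\phi(x,y)-\phi(x',y)\big)\,dy,\\
\Lambda_j=\max\big\{\operatorname{Re}\sqrt{i\cc_j(x,x')}:\ m_j(x)=m_j(x'),\ \bb_j(x,x')=0\big\}.
\end{gather*}
Square roots have nonnegative real part.

\begin{proposition}\label{data}
For every $\beta$ there are $m,\chi,\zeta\in C_c^\infty(\R)$ and $\delta>0$, with $\int m=1$, $\int\zeta=0$ and $\chi\ge0$, such that
\[
\phi(k)=\big(m(k_1)m(k_2)+\delta\chi(k_1)\zeta(k_2)\big)\prod_{j\ge3}m(k_j)
\]
is nonnegative and has the following properties.
\begin{enumerate}[(i),leftmargin=*]
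\item $\Lambda:=\Lambda_1>0$, and $\Lambda_j=0$ for $j\ge2$.
\item $m_1=m$ is a positive constant on $\mathsf P=\{1\le|x|\le4\}$. Every pair attaining $\Lambda$ lies in $\mathsf P\times\mathsf P$. At one of its points $\chi>0$, and the other lies outside $\supp\chi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\psi$ be an even bump, positive exactly on $(-1,1)$, and consider first $\phi=\prod\psi(k_j)$. For $|x|\ge1$ only the gain term contributes to $\mu_1(x)$. It vanishes for $|x|\ge3$. It is positive at $x=1.2$, because of the resonance of $(1.2,0,\dots)$ with $0$ and $(0.6,\pm0.6\sqrt{\beta_1/\beta_2},0,\dots)$. So $\mu_1$ is not constant on $[1,4]$.

Next put $F(x,v)=\int2\operatorname{Re}\Sigma(x,v,y')\prod_{j\ge3}\psi(y'_j)\,dy'$. When $v^2>4d$, conservation of energy removes the term $\phi(k+p)\phi(k+q)$ from $\operatorname{Re}\Sigma$. The other term is an integral over hyperplanes, and gives $F(x,v)\sim1/|v|$ for $x\in\mathsf P$. Choose $4<v_1<v_2$ with $F(x,v_1)>F(x,v_2)$ on $\mathsf P$.

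Let $\tilde\psi$ be even, equal to $1$ on $[-4,4]$, with $\tilde\psi'<0$ on $(4,v_2+1)$, and zero beyond. Let $m$ be $\psi+\epsilon_0\tilde\psi$, normalized. For small $\epsilon_0$ both facts persist for $\phi_0=\prod m(k_j)$, with $m$ replacing $\psi$ in $F$. Note that $\mathsf P$ is a whole level set of $m$, and that $\mu_1$ and $F$ are even in each variable. Let $\zeta$ be even, of mean zero, and made of narrow positive bumps at $\pm v_1$ and negative bumps at $\pm v_2$, so that $\int\zeta(v)F(x,v)\,dv>0$ on $\mathsf P$. Then $\zeta$ is a smooth function of $m$. Choose a closed interval $\mathsf I\subset(1,4)$ on which $\mu_1'\ne0$, and $\chi\ge0$ supported inside it, with $\chi(x_0)>0$ for some $x_0$.

Now let $\delta$ be small. For $j\ge2$, $\phi$ depends on $k_j$ only through $m(k_j)$, and $m_j$ is a strictly increasing function of $m$. Hence $m_j(x)=m_j(x')$ implies $\cc_j=0$. For $j=1$ and $m(x)=m(x')$,
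\[
\cc_1=\delta\big(\chi(x)-\chi(x')\big)\int\big(\Sigma(x,y)+\overline{\Sigma(x',y)}\big)\zeta(y_2)\prod_{j\ge3}m(y_j)\,dy .
\]
Since $\mu_1$ is still injective on $\mathsf I$, this gives (ii). By the implicit function theorem there is $x'$ near $-x_0$ with $\mu_1(x')=\mu_1(x_0)$. There $\operatorname{Re}\cc_1>0$, and so $\Lambda>0$.
\end{proof}

\subsection{The instability theorem}
We prove the following more precise form of Theorem \ref{main}.

\begin{theorem}\label{general}
Let $d\ge9$ and $1<\gamma\le\frac54$, let $\beta$ be generic, and let $\phi$ be as in Proposition \ref{data}. There are $c_0>0$ and $f\in C_c^\infty(\R^{d-1})$ such that, for all large $L$, there are $x\in\Z_L$, a time
\[
t_*=\Big(\frac{d-1-\gamma}{4\Lambda}+o(1)\Big)L^{1/2}\alpha^{-3/2}\log L,
\]
and an event $\mathcal E$ of overwhelming probability on which the solution is smooth up to time $t_*$, with
\[
\Big|L^{1-d}\sum_yf(y)\Big(\E\big[\mathbf 1_{\mathcal E}|a_{(x,y)}(t_*)|^2\big]-\phi(x,y)\Big)\Big|\ge c_0 .
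\]
\end{theorem}

\section{Formal derivation of the instability}\label{s:formal}
Only the passage to the reduced system in Step 3 is formal. The identities of this section are used in the proof. Put
\[
\kappa=(\alpha L)^{1/2},\qquad t_0=\kappa\tau,\qquad t=t_0s,\qquad\varsigma=\kappa^{-1}L^{1-d/2}.
\]
Then $L^{-1/8}\le\kappa\ll1$, $t_0=\frac12\kappa^{-3}L^2$, $\alpha t_0=\frac12\kappa^{-1}L$ and $\alpha^2t_0=\frac12\kappa$. Dots denote derivatives in $s$.

\smallskip\noindent\underline{Step 1: the interactions along the axes.}
Let $\mathbb A$ be the union of the coordinate axes, and $\vartheta(p,q)=1-\mathbf 1_{\mathbb A}(p)-\mathbf 1_{\mathbb A}(q)$. Multiplying $a$ by $\exp(-2i\alpha t\|g\|_{\ell^2}^2/N)$ turns \eqref{NLS} into
\begin{equation}\label{aeq}
\dot a=i\kappa^{-1}\sum_j\big(\rho_j(a)\od+\cH_j\rho_j(a)\big)a+i\cN(a,a,a),
\end{equation}
where
\begin{gather*}
\cN(w_1,w_2,w_3)(k)=\frac{\alpha t_0}N\sum_{p,q}\vartheta(p,q)\,\e(-t\Omega)\,w_1(k+p)\overline{w_2(k+p+q)}w_3(k+q),\\
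(\cH_jP)(x,x')=\mathbf 1_{x\ne x'}\sum_{q\ne0}P(x+q,x'+q)\,\e\big(2t\beta_j(x-x')q\big).
\end{gather*}

\noindent\underline{Step 2: the rotating frame.}
We seek $a=Vb$ with $V=V_1\otimes\dots\otimes V_d$ and $V(0)=I$. Put $r_j=\kappa^{-1}(\rho_j(b)-m_j)$, $P_j=V_j\rho_j(b)V_j^*$, and
\begin{align*}
\cQ(V_j,r_j)&=V_jr_j-\Big(r_j(0)+\int_0^sV_j\dot r_jV_j^*\Big)\dg V_j,\\
\cO_j&=\kappa^{-1}(\cH_jP_j)V_j-i\kappa^{-2}\Big(\int_0^s[\cH_jP_j,P_j]\dg\Big)V_j,\\
\cR_j&=\dot V_j-i\kappa^{-1}[V_j,m_j]-i\cQ(V_j,r_j)-i\cO_j,\qquad
\cR_0=\dot b-iV^*\cN(Vb,Vb,Vb).
\end{align*}
Note that $\cQ(I,r)=r\od$.

We fix a large constant $R$, and cut $V_j-I$, $r_j$ and $\cH_jP_j$ to $J\times J$, where $J=\Z_L\cap[-R,R]$. All vectors then have bounded Fourier support. Constants may depend on $R$. It is chosen in Section \ref{s:constr} so that the cut has no effect on \eqref{aeq}.

\begin{lemma}\label{frame}
Suppose that $s$, $|V_j|$ and $\|b\|_{\ell^2}$ are at most $L^d$, and that $\cR_j=O(L^{-A})$ for $1\le j\le d$. Then $V^*V-I=O(L^{C-A})$, and $a=Vb$ solves \eqref{aeq} with error $V\cR_0+O(L^{C-A})$, where $C=C(d)$. The same holds for first variations of $(V,b)$ of polynomial size, if the variations of the $\cR_j$ are $O(L^{-A})$.
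\end{lemma}

\begin{proof}
Drop the index $j$, and write $\rho=\rho_j(b)$ and $H=\cH_jP_j$. By definition,
\[
\dot V=i\kappa^{-1}\big(V\rho+(H-\mathsf D)V\big)+\cR,\qquad
\mathsf D=\rho(0)\dg+\int_0^s\big(V\dot\rho V^*+i\kappa^{-1}[H,P]\big)\dg .
\]
Up to terms linear in $\cR$, we get
\[
\partial_s(V^*V)=i\kappa^{-1}[V^*V,\rho],\qquad\dot P=V\dot\rho V^*+i\kappa^{-1}[H-\mathsf D,P].
\]
The first equation is isometric, so $V^*V-I$ is small. The diagonal of the second shows that $P\dg-\mathsf D$ is small. Hence $\dot V_j=i\kappa^{-1}(P_j\od+H)V_j$ and $\rho_j(a)=P_j$, up to $O(L^{C-A})$. This is the claim. For variations, differentiate the same identities.
\end{proof}

\noindent\underline{Step 3: the reduced system.}
For a fixed $V$, let $n$ and $n_0$ be the diagonals of $V\phi V^*$ and $VV^*$. Define
\begin{gather*}
\cS[f_1,f_2,f_3](k)=N^{-2}\sum_{p,q}f_1(k+p)f_2(k+p+q)f_3(k+q)\int_0^{L^{1/2}}\e(-\ell\,\Omega)\,d\ell,\\
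\Sigma_V=2\cS[n_0,n,n]-\cS[n,n_0,n],\\
\cC_j(V)=\Tr_j\big(V^*\cS[n,n,n]V-V^*\Sigma_VV\phi\big)+\text{adjoint}.
\end{gather*}
Second order perturbation theory suggests that $\dot r_j\approx\cC_j(V)$, and $\cO_j$ oscillates rapidly. This leads to
\begin{equation}\label{red}
\dot V_j=i\kappa^{-1}[V_j,m_j]+i(V_jr_j-\dd_jV_j),\qquad
\dot r_j=\cC_j(V),\qquad\dot\dd_j=\big(V_j\cC_j(V)V_j^*\big)\dg .
\end{equation}
The instability is seeded by $Z_j=\kappa^{-1}(\rho_j(g)-m_j)$, whose norm is about $\varsigma$.

\smallskip\noindent\underline{Step 4: linearization.}
By Poisson summation and stationary phase, $\Sigma_I$ and $\cC_j(I)$ are smooth functions which differ from $\Sigma$ and $\mu_j$ by $O(L^{-1})$ in every $C^k$ norm. We keep the same letters for them and for the resulting $\bb_j,\cc_j$. The numbers $\Lambda_j$ always refer to the limit.

The system \eqref{red} has the solution $V=I$, $r_j=\dd_j=s\mu_j$. Linearize in one coordinate, and let $(X,\delta r,\delta\dd)$ be the variation. The Hermitian part of $X$ evolves by a commutator with $\kappa^{-1}m_j+s\mu_j$, hence isometrically. A skew-Hermitian $X$ does not change $n$ or $n_0$ to first order, and a direct computation gives $\partial\cC_j(I)X=(\bb_j+\cc_j)\circ X$. Each off-diagonal entry thus obeys
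\begin{equation}\label{pair}
\dot X=-i\omega(s)X+i\,\delta r,\qquad\delta\dot r=(\bb_j+\cc_j)X,\qquad
\omega(s)=\frac{m_j(x)-m_j(x')}\kappa+s\bb_j .
\end{equation}
If $\omega\equiv0$, then $\ddot X=i\cc_jX$, and $X$ grows at the rate $\operatorname{Re}\sqrt{i\cc_j}$. We expect $V_1-I$ to have size
\[
\w(s)=\varsigma e^{\Lambda s},
\]
which reaches one at $s\sim\log L$, while $t/\tau=\kappa s$ is still small.

\section{Feynman trees: bounds in a random frame}\label{s:trees}

\subsection{Gaussian inequalities}
Let $G,G'$ be independent standard Gaussian vectors. We use three facts.
\begin{enumerate}[(G1),leftmargin=*]
\item For smooth $F$ with values in a normed space, $\|F(G)-\E F\|_{L^p}\le\frac\pi2\|F'(G)G'\|_{L^p}$ \cite[Theorem 2.2]{P1}.
\item If $A$ is a contraction between Euclidean spaces, the $L^p$ norm of any seminorm of $AG'$ is at most that of a standard Gaussian vector in the target. This is Jensen's inequality. Since $g$ is a Lipschitz function of a Gaussian vector, (G1) therefore holds for functions of $g$, with $DF\,G'$ on the right and another constant.
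\item For deterministic matrices of dimension at most $L^C$,
\[
\Big|\sum G_iA_i\Big|\prec\Big|\sum A_iA_i^*\Big|^{1/2}+\Big|\sum A_i^*A_i\Big|^{1/2}
\]
\cite[\S9.8]{P2}. In particular, a sum of independent symmetric matrices is bounded by the $\ell^2$ sum of their norms. Applying the inequality twice bounds $|\sum G_iG'_jA_{ij}|$ by the norms of the four operators obtained by attaching each of $i,j$ to the row or the column index.
\end{enumerate}

\subsection{Time-independent trees}
Let $\tau_z$ be multiplication by $\e(k\cdot z)$. The law of $g$ is invariant under $g\mapsto e^{i\theta}\tau_zg$. A matrix $M(g)$ on $J$, acting on coordinate $j$, is \emph{admissible} if it is smooth in $g$ and, for some $q$,
\[
M(e^{i\theta}\tau_zg)=\e(qz_j)\,\tau_zM(g)\tau_z^{-1}.
\]
It is \emph{neutral} if $q=0$. It has \emph{size} $\sigma$ if $|M|+L^{1/2}|DM|\prec\sigma$. A deterministic matrix supported on a single diagonal is admissible. If $M$ is neutral, $\E M$ is diagonal. Then (G1) and (G2) give
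\begin{equation}\label{deloc}
|DM|_2\prec\sigma L^{-1/2}\quad\Longrightarrow\quad|M\od|\prec\sigma,\quad|\operatorname{tr}(AM\od)|\prec\sigma L^{-1/2}
\end{equation}
for deterministic $A$ with $|A|_2\le1$. Here and in the definition of size, $|DM|$ means $|DM|_2$.

A \emph{vertex} is a trilinear map of the same form as $\cN$, with a kernel $T(p,q)$ of bounded support. Its norm is
\[
\|T\|=\|T\|_{\ell^2}+\sup_p\sum_q|T(p,q)|+\sup_q\sum_p|T(p,q)| .
\]
A \emph{tree} $w$ is built from copies of $g$, its leaves, by finitely many applications of vertices and admissible matrices. Let $\sigma(w)$ be the product of their norms and sizes. The estimates below are multilinear, and each moment of the output requires only finitely many moments of the matrices.

\begin{proposition}\label{trees}
Let $w,w'$ be trees, and write $\sigma=\sigma(w)$, $\sigma'=\sigma(w')$.
\begin{enumerate}[(i),leftmargin=*]
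\item If $\Phi$ is a deterministic real-linear map into matrices of dimension at most $L^C$, then $|\Phi w|\prec\sigma\,\E|\Phi G|$. In particular $\|w\|_{(j)}\prec\sigma$.
\item The operator $v\mapsto T(v,w,w')$ has norm $\prec\|T\|\sigma\sigma'$ on $\ell^2$. The same holds with $v$ in the other slots.
\item If a subtree of $w$ is replaced by a variable $v$, the resulting operator on $\ell^2$ has norm $\prec$ the product of the remaining norms and sizes.
\item Let $\bar\rho_j(w,w')$ be the expectation of $\rho_j(w,w')$ over the leaves, with the matrices held fixed. The entries of $\rho_j-\bar\rho_j$ are $\prec L^{2-d/2}\sigma\sigma'$. If no matrix acts on coordinate $j$, the off-diagonal entries of $\rho_j$ are $\prec L^{(1-d)/2}\sigma\sigma'$.
\end{enumerate}
\end{proposition}

\begin{proof}
We use induction on the number of vertices, and then on the number of matrices that are not deterministic. The operator in (iii) is a product of matrices and of operators as in (ii) built from smaller trees. So (iii) follows from the induction hypothesis.

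(i) Phase invariance gives $\E w=0$, and by (G1) we must bound $\Phi(Dw\,G')$. The leaves contribute $AG'$, where $A$ has norm $\prec\sigma$ by (iii). We apply (G2) conditionally on $g$.

A matrix $M$ contributes the tree in which $M$ is replaced by $DM\,G'$. By (G2) we may replace this by $|DM|_2\widetilde M$, where $\widetilde M$ is a standard Gaussian matrix independent of $g$. Split $\widetilde M$ into its $O(L)$ diagonals. These are independent and symmetric, with norms $\prec1$. Conditionally on $\widetilde M$, each is a deterministic admissible matrix, so the induction hypothesis applies. By (G3), summing over the diagonals costs $L^{1/2}$, which is compensated by $|DM|_2$.

(ii) By phase invariance, only the product of a conjugated and an unconjugated tree can have nonzero mean. By translation covariance, $\E[w(k)\overline{w'(k')}]$ is supported on one value of $k-k'$, and by (i) it is $\prec\sigma\sigma'$. The mean of our operator is therefore a weighted shift, of norm $\prec\|T\|\sigma\sigma'$.

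For the fluctuation we apply (G1). Derivatives of matrices are treated as in (i). Derivatives of the leaves of $w$ lead, by (G2), to $\sigma\,T(\cdot,G,w')$. Conditioning on $G$ and applying (i) to $w'$ leaves us with $\sigma\sigma'\,T(\cdot,G,G')$. The leaves of $w'$ are treated in the same way.

Of the four operators in (G3), two group one wave against three. By conservation of momentum they have orthogonal rows or columns, so their norms are at most $\|T\|_{\ell^2}$. The other two are block diagonal, with blocks labelled by $p$, by $q$, or by $2k+p+q$. Blocks of the first two kinds are bounded by Schur's test. Those of the last kind have Hilbert--Schmidt norm at most $\|T\|_{\ell^2}$.

(iv) Let $\Phi(M,g)$ be an entry of $\rho_j(w,w')$, as a function of the matrices and the leaves. By (iii) and \eqref{row}, $\|\nabla_g\Phi\|_{\ell^2}\prec L^{(1-d)/2}\sigma\sigma'$. Apply (G1) to $\Phi-\bar\Phi$, and treat the derivatives of matrices by induction as in (i). It remains to bound the expectation. In the second assertion it vanishes, by translation invariance in coordinate $j$, at every stage of the induction.

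For the first assertion, let $(g,g^v)$ be the stationary Ornstein--Uhlenbeck process at times $0$ and $v$ in the Gaussian case, and Brownian motion of the phases in the other case. Then
\[
\frac d{dv}\E\,\Phi(M(g^v),g)=-c(v)\sum_{M}\sum_{x,x'}\E\big[\nabla M_{xx'}(g^v)\cdot\nabla_g\partial_{M_{xx'}}\Phi\big].
\]
Here $c(v)$ is a constant times $e^{-v}$ or $1$, real and imaginary parts are treated separately, and the gradients are in the Gaussian variables or the phases. By the spectral gap it suffices to integrate over $v\lesssim\log L$.

The proof of (i)--(iii) used only the symmetries and the Lipschitz dependence on a Gaussian vector. It therefore applies to trees with leaves $g$ and matrices $M(g^v)$. Since $\partial_{M_{xx'}}$ inserts a matrix unit, each of the $O(L^2)$ terms is $\prec L^{-1/2}L^{(1-d)/2}\sigma\sigma'$.
\end{proof}

\subsection{Time dependence}
From now on $s\in[0,S]$, where $1\le S\lesssim\log L$ and $\w(S)\prec1$. The value of $S$ is fixed in Lemma \ref{linear}. Expand a random path as $X(s)=\sum_{n\ge0}X_n\cos(\pi ns/S)$. We say that it has \emph{$\cA$-size} $\sigma$ if
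\[
\sum_n\log^k(L+n)\|X_n\|_{L^p(\mathbb P)}\le C_{k,p,\epsilon}L^\epsilon\sigma\quad\text{for all }k,p,\epsilon .
\]
The \emph{$\cV$-size} is defined with the additional weight
\[
\mathfrak m(n)=\min\big(\langle\kappa n\rangle^{3/4},\kappa^{-3/2}\big).
\]
The coefficients may be measured in $|\cdot|$, in $|\cdot|_2$, or as admissible matrices. A path $E$ has \emph{$\cB$-size} $\sigma$ if $E(0)\prec\sigma$ and $\int_0^se^{i\nu s'}\dot E\,ds'$ has $\cA$-size $\sigma$ for all real $\nu$, up to powers of $\log(L+|\nu|)$. Such powers are absorbed by the definitions, and we omit them. A \emph{weighted} size is a size of $X/\w$; for $\cB$ we divide $E(0)$ by $\varsigma$ and $\dot E$ by $\w$. Weighted size $\sigma$ implies size $\sigma$, and size $\varsigma\sigma$ implies weighted size $\sigma$.

Computing the cosine coefficients, with integrations by parts for (T2) and (T3), gives the following.
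\begin{enumerate}[(T1),leftmargin=*]
\item $e^{i\nu s}$ has $\cA$-size $1$ and $\cV$-size $\mathfrak m(\nu)$. Its integrals $\int_0^se^{i\nu s'}ds'$ and $\int_0^se^{-\Lambda(s-s')}e^{i\nu s'}ds'$ have $\cA$-size $\langle\nu\rangle^{-1}$. Hence $\cA$ and $\cV$ are algebras, a multilinear expression may be estimated on exponentials, and a weight $\w$ passes from one input to the output.
\item If $|X(0)|+\int|\dot X|\prec\sigma$ and $\sup|\ddot X|\prec L^C\sigma$, then $X$ has $\cB$-size $\sigma$, and hence $\cA$-size $\sigma$.
\item If $X$ and $\kappa\dot X$ have $\cA$-size $\sigma$, then $X$ has $\cV$-size $\sigma$.
\end{enumerate}
In particular, $\cQ(V_j,E)$ has $\cA$-size $\sigma$ if $V_j-I$ has $\cA$-size $1$ and $E$ has $\cB$-size $\sigma$.

Given $V$ and a large fixed $K$, define
\[
b=\sum_{n\le K}b_n,\qquad b_0=g,\qquad b_n=i\sum_{n_1+n_2+n_3=n-1}\int_0^sV^*\cN(Vb_{n_1},Vb_{n_2},Vb_{n_3}).
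\]
Then $r$, $P$, $\cO$ and $\cR$ become functions of $(V,g)$. For $n\ge1$ let $r^{(n)}$ be the part of $r$ with $n$ vertices, and $\bar r^{(n)}$ its expectation with $V$ held fixed.

\begin{lemma}\label{iterates}
Let $V_j-I$ be admissible of $\cA$-size $1$, and let $X$ be any random path of $\cA$-size $1$ in $|\cdot|_2$.
\begin{enumerate}[(i),leftmargin=*]
\item $b_n$ has $\cA$-size $\kappa^{n/2}$ in $\|\cdot\|_{(j)}$, and $r^{(n)}$ has $\cB$-size $\kappa^{n/2-1}$ in $|\cdot|$.
\item In $|\cdot|_2$, $\partial_Vr^{(n)}[X]$ has $\cB$-size $\kappa^{n/2-1}$, and $\partial_gr^{(n)}$ has $\cB$-size $\kappa^{n/2}\varsigma L^{-1/2}$.
\item $r^{(n)}-\bar r^{(n)}$ and $\partial_V(r^{(n)}-\bar r^{(n)})[X]$ have $\cB$-size $\kappa^{n/2-1}L^{4-d/2}$ in $|\cdot|_2$.
\end{enumerate}
If the size of $X$ is weighted, so are the bounds involving $X$.
\end{lemma}

\begin{proof}
Multiply $\cN$ by a smooth cutoff equal to $1$ on $[0,S]$, and write it as $\int e^{i\nu s}T_\nu\,d\nu$. By Lemma \ref{count},
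\[
\|T_\nu\|\prec\alpha\sqrt{t_0}\,\langle\nu/L^3\rangle^{-2}.
\]
Hence $\int\|T_\nu\|\langle\nu+\nu'\rangle^{-1}d\nu\prec\kappa^{1/2}$, uniformly in $\nu'$. By (T1), $b_n$ is a superposition of time-independent trees of total size $\kappa^{n/2}$. The same applies to $\int e^{i\nu s'}\dot r^{(n)}ds'$, because $\dot r^{(n)}$ contains exactly one vertex that is not yet integrated. Now (i) follows from Proposition \ref{trees}(i) and \eqref{row}.

For (ii), $X$ acts on a single subtree. We use the third inequality of \eqref{row}, then Proposition \ref{trees}(iii), then the second inequality of \eqref{row}. For a leaf the first step is omitted. For (iii), apply Proposition \ref{trees}(iv) with $X$ a matrix unit. A linear map on $J\times J$ matrices has norm at most $CL^2$ times its largest entry.
\end{proof}

\section{The collision term in the rotating frame}\label{s:coll}

\subsection{Factorization}
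The spectrum $\phi$ is a sum of two tensor products. After expanding $V_j=I+(V_j-I)$, the quantities $\cC_j$, $\bar r_j^{(1)}$ and $\bar r_j^{(2)}$ are therefore time integrals of products of one-dimensional factors. The factor in coordinate $j$ is a matrix, and the others are normalized traces $L^{-1}\operatorname{tr}$. Call a coordinate \emph{free} if no $V_i-I$ and no variation $X$ acts on it.

For a matrix $A$ of bounded support and times $t,t'$, define its kernel on $[0,L]^2$ by
\[
\widetilde A(z,z')=L^{-1}\sum A(x,x')\,\e(xz+\beta_itx^2-x'z'-\beta_it'x'^2).
\]
An identity matrix may be cut to a bounded range wherever it occurs below. The kernel is bounded by $C|A|$, as are the $L^2$ norms of its rows and columns. Moreover $\|\widetilde A\|_{L^2}=|A|_2$ and $\|\widetilde A(z,z)\|_{L^2_z}\lesssim|A|_2$. Let $\langle A_1,A_2,A_3\rangle$ be the matrix with kernel $\widetilde A_1\overline{\widetilde A_2}\widetilde A_3$. By Schur's test,
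\begin{equation}\label{schur}
|\langle A_1,A_2,A_3\rangle|\lesssim\sup|\widetilde A_1|\,|A_2||A_3|,\qquad
|\langle A_1,A_2,A_3\rangle|_2\le|A_1|_2\sup|\widetilde A_2|\sup|\widetilde A_3|,
\end{equation}
and likewise with the indices permuted.

Thus each one-dimensional factor is bounded by the product of the operator norms of its matrices. If one matrix is measured in $|\cdot|_2$, so is the result. This remains true when that matrix sits in a traced coordinate, since $L^{-1}|\operatorname{tr}A|\lesssim L^{-1/2}|A|_2$ and $|A'|_2\lesssim L^{1/2}|A'|$.

In a free coordinate, with $\ell=t-t'$, the factor $\langle\cdot,\cdot,\cdot\rangle$ is a smoothly weighted sum $L^{-2}\sum_{p,q}\e(-2\ell\beta_ipq)$. By Lemma \ref{weyl}, the product of $d-2$ such factors is $O(\langle\ell\rangle^{2-d})$ for $\ell\le L^{1/2}$, and its integral over $[L^{1/2},L^3]$ is $O(L^{-1})$. In particular:
\begin{equation}\label{Cbound}
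\parbox{0.85\textwidth}{the multilinear terms of $\cC$ with at most two non-free coordinates are bounded uniformly in $L$, in both of the above senses, and the others are $O(L^{1/2})$.}
\end{equation}

Two further estimates apply to off-diagonal parts. If $A$ is neutral and admissible of size $1$, then \eqref{deloc} gives
\begin{equation}\label{supk}
\sup_{t,t'\le L^3}\ \sup_{z,z'}|\widetilde{A\od}|\prec L^{-1/2}.
\end{equation}
For any $A$, and fixed $t-t'$ and $z_0$,
\begin{equation}\label{smooth}
\int_0^S\!\!\int_0^L|\widetilde{A\od}(z,z-z_0)|^2\,dz\,ds\lesssim SL^{-1}|A|_2^2 .
\end{equation}
Indeed, Parseval's identity in $z$ separates the diagonals of $A$. Along a nonzero diagonal the frequencies $\beta_i(x^2-x'^2)$ differ by nonzero multiples of $2\beta_i/L^2$, so Parseval's identity in $t$ applies on each interval of length $L^2/2\beta_i\ll t_0$.

\subsection{Comparison with the reduced system}
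Consider frames satisfying
\begin{equation}\tag{H}\label{H}
\parbox{0.85\textwidth}{$V_j-I$ is neutral and admissible of weighted $\cV$-size $1$, and for $j\ge2$ it has $\cV$-size $\kappa^{-1}L^{-3}$ in $|\cdot|_2$.}
\end{equation}

\begin{proposition}\label{coll}
Assume \eqref{H}, and let $E=r-Z-\int_0^s\cC(V)$. Then $E$ has $\cB$-size $\kappa^{1/2}$ in $|\cdot|$. If $X$ has $\cV$-size $1$ in $|\cdot|_2$, then $\partial_VE[X]$ has $\cB$-size $\kappa^{1/2}$ in $|\cdot|_2$, and the same holds for weighted sizes. Finally, $E\od$ is admissible of weighted $\cA$-size $\kappa^{1/2}$.
\end{proposition}

\begin{proof}
The last claim follows from the second, Lemma \ref{iterates}(ii) and \eqref{deloc}, because $DE=\partial_gE+\partial_VE[DV]$. Lemma \ref{iterates} covers the terms $r^{(n)}$ with $n\ge3$. It also allows us to replace $r^{(1)}$ and $r^{(2)}$ by their expectations, as $L^{4-d/2}\le\kappa$.

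It remains to compare $\partial_s(\bar r^{(1)}+\bar r^{(2)})$ with $\cC(V)$. By (T1) and (T2), we may take each $V_j-I$, and $X$, to be a fixed matrix times an exponential in $s$. We then bound the difference in $L^1_s$. A weight only produces a factor $e^{-\Lambda(s-s')}\le1$.

\smallskip\noindent\underline{Step 1: negligible terms.}
Every term is bounded by $\kappa^{-1}(\alpha t_0S)^2\prec\kappa^{-3}L^2$ times the norms of its matrices. By \eqref{H}, those containing a factor $V_j-I$ with $j\ge2$ are $\prec\kappa^{-4}L^{-1}\le\kappa^{1/2}$, and we discard them. We do the same in $\cC$. Now only coordinate $1$ and the coordinate of $X$ can fail to be free.

A constraint that two momenta agree in one coordinate is an average over translations, so it does not affect the one-dimensional bounds. In a free coordinate where it is not automatic, it gains $L^{-1}$. A term with $d-3$ such gains is negligible. We may therefore use Wick's rule for random phases too. We may also drop all factors $\mathbf 1_{\mathbb A}$ from $\vartheta$, except those applied to the momentum transferred by a closed line.

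Two kinds of pairings remain. In the first, each vertex acts as a potential, equal to the density of a closed line with its Fourier modes in $\mathbb A$ removed. In the second, three lines join the two vertices.

\smallskip\noindent\underline{Step 2: potentials.}
A density has no modes outside $\mathbb A$ unless two coordinates are not free. So these terms vanish unless $X$ acts on a coordinate $j\ge2$ and lies on a closed line. The potential is then $\alpha t_0\,\mathsf p[A_1]\mathsf p[A_j]$, where $\mathsf p[A](z)=\widetilde{A\od}(z,z)$, $A_1$ is admissible, and $|A_j|_2\lesssim|X|_2$. By translation covariance it contributes only to $E_j$, so coordinate $1$ is traced.

At first order this trace is $L^{-1}\int\mathsf p[A_1]\mathsf p[A_1']$ with $A_1'$ admissible, which is $\prec L^{-1}$ by \eqref{supk}. Coordinate $j$ gives $L^{-1/2}|X|_2$ by \eqref{smooth}. The total is $\kappa^{-1}\alpha t_0L^{-3/2}|X|_2\le\kappa^{-2}L^{-1/2}|X|_2$.

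At second order, the potential must act at a time $t'$ on the closed line that creates a second potential at time $t$. That line is a tensor product. Its factors in coordinates $1$ and $j$ have Hilbert--Schmidt norms $\prec1$ and $\prec\|\mathsf p[A_j](t')\|_{L^2_z}$. Apply \eqref{smooth} to both of them in $t$, and to $A_j$ in $t'$. The trace contributes $L^{-1}\|\mathsf p[A_1']\|_{L^2_z}\prec L^{-1}$. The total is
\[
\kappa^{-1}(\alpha t_0)^2L^{-5/2}|X|_2\le\kappa^{-3}L^{-1/2}|X|_2\le\kappa^{1/2}|X|_2 .
\]

\noindent\underline{Step 3: off-diagonal lines.}
Let $s'=s-\ell/t_0$, $\Gamma=V(s)\phi V(s')^*$ and $\Theta=V(s)V(s')^*$. Since $2\alpha^2t_0=\kappa$, the pairings of the second kind add up to
\[
\Tr_j\int_0^tV(s)^*\Big(\langle\Gamma,\Gamma,\Gamma\rangle V(s')-\big(2\langle\Theta,\Gamma,\Gamma\rangle-\langle\Gamma,\Theta,\Gamma\rangle\big)V(s')\phi\Big)d\ell+\text{adjoint}.
\]
The first term comes from $\dot b_1b_1^*$ and the others from $\dot b_2g^*$. The free coordinates make the integral converge, and allow us to restrict it to $\ell\le L^{1/2}$.

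Split each of the three lines into its diagonal and off-diagonal parts. An off-diagonal part not containing $X$ gains $L^{-1/2}$, by \eqref{schur} and \eqref{supk}. Otherwise, the only possible off-diagonal part is a matrix $A\od$ containing $X$. The other two lines in its coordinate are then convolution kernels, whose product is bounded in $L^2$. Integrating \eqref{smooth} against the square of this product gains $L^{-1/2}$ again. So we may keep only the diagonal parts.

\smallskip\noindent\underline{Step 4: memory.}
What remains differs from $\cC_j(V(s))$ in two ways. The upper limit $t$ matters only for $s\le L^{1/2}/t_0$, which is negligible. Replacing $s'$ by $s$ in an exponential of frequency $\nu$ costs $\min(1,\langle\nu\rangle\ell/t_0)$. After integration against $\langle\ell\rangle^{2-d}$, this is $\lesssim\kappa^{3/2}\mathfrak m(\nu)$.
\end{proof}

\section{Instability of the reduced system}\label{s:inst}

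\subsection{The linear propagator}
\begin{lemma}\label{prop}
For each $j$ and $\theta>0$, the propagator of \eqref{red}, linearized at $V=I$ in coordinate $j$, has norm at most $C_\theta e^{(\Lambda_j+\theta)(s-s')}$ for $0\le s'\le s\le\log^2L$. This holds both in $|\cdot|$ and in $|\cdot|_2$.
\end{lemma}

\begin{proof}
The Hermitian part of $X$ evolves isometrically. It drives the diagonal unknowns through bounded operators, and enters \eqref{pair} as a source. So it suffices to treat \eqref{pair}. Drop the index $j$ from $m,\mu,\bb,\cc$, and put $c=\bb+\cc$.

With $\omega$ frozen, the growth rate is $\Lambda(\omega,c)=\frac12\operatorname{Re}\sqrt{4ic-\omega^2}$. It is nonincreasing in $|\omega|$, strictly where it is positive, and tends to zero at infinity. Let $\mathsf U$ be the $2\times2$ propagator over a time $\ell$, starting from the detuning $\omega$, and let $\mathsf U_0=\operatorname{diag}(e^{-i\omega\ell-i\bb\ell^2/2},1)$. For frozen $\omega$, unitary triangularization gives $|\mathsf U|\lesssim\langle\ell\rangle e^{\Lambda(\omega,c)\ell}$, uniformly in $\omega$. In general, integration by parts gives
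\begin{equation}\label{large}
|\mathsf U-\mathsf U_0|\lesssim\langle\ell\rangle^2/|\omega|\qquad\text{for }|\omega|\gg\langle\ell\rangle^2 .
\end{equation}
Cut time into intervals of a large fixed length. We find $b_0>0$ such that the propagator from $s'$ to $s$ satisfies
\begin{equation}\label{scalar}
|\mathsf U|\le C_\theta\exp\int_{s'}^s\big(\Lambda(\omega(v),c)+\theta\big)dv\quad\text{if }|\bb|\le b_0,\qquad
|\mathsf U|\le C_\theta e^{\theta(s-s')}\quad\text{otherwise}.
\end{equation}
In the second case we used that $\omega(v)$ leaves any bounded set in bounded time. By compactness, after decreasing $b_0$, we have $\Lambda(0,c)\le\Lambda_j+\theta$ whenever $|\bb|\le b_0$ and $|m(x)-m(x')|\le b_0$. If $|m(x)-m(x')|>b_0$, then $|\omega|\gtrsim\kappa^{-1}$. This proves the bound in $|\cdot|_2$.

For the operator norm, let $0\le\psi\le1$ be a smooth function of $m(x)-m(x')$, equal to $1$ near $0$ and supported in $[-b_0,b_0]$. Replace $\delta r$ by
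\[
\delta r-i\kappa\,\frac{(1-\psi)c}{m(x)-m(x')}\circ X .
\]
Entrywise multiplication by a smooth function is bounded in $|\cdot|$, by Fourier expansion. So this substitution replaces $c$ by $\psi c$, up to a perturbation $O(\kappa\log^2L)$ which Gronwall's lemma absorbs.

For the new system, \eqref{scalar} gives $|\mathsf U|\lesssim e^{(\Lambda_j+2\theta)\ell}$ for all $(x,x')$ and \emph{all} real initial detunings $\omega$. This bound and \eqref{large} persist when $(\omega,\bb,\psi c)$ is moved by $\langle\ell\rangle^{-2}$ in the complex domain. By Cauchy's estimates, each derivative of $\mathsf U-\mathsf U_0$ in $(\omega,x,x')$ is
\[
\lesssim\langle\ell\rangle^Ce^{(\Lambda_j+2\theta)\ell}\langle\omega\rangle^{-1}.
\]
After a cutoff in $(x,x')$, its Fourier transform is therefore integrable, with norm $\lesssim\langle\ell\rangle^Ce^{(\Lambda_j+2\theta)\ell}$. The actual detuning has the form $F(x)-F(x')$, with $F=\kappa^{-1}m+s'\mu$. Hence each Fourier mode, and also $\mathsf U_0$, acts by multiplication on the left and right by diagonal unitary matrices.
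\end{proof}

\subsection{Growth of the seed}
Let $Y^{\rm lin}=(X^{\rm lin},\delta r,0)$ be the solution of the linearized system in coordinate $1$ with data $(0,Z_1\od,0)$.

\begin{lemma}\label{linear}
There is $C_1$ such that, for each small $\eta>0$, there is $S=(1+o(1))\Lambda^{-1}\log(1/\varsigma)$ with $\w(S)\prec1$ and the following properties.
\begin{enumerate}[(i),leftmargin=*]
\item With overwhelming probability, $|Y^{\rm lin}(s)|\le C_1\eta\,e^{-\frac34\Lambda(S-s)}$ on $[0,S]$.
\item For some $x$, $\big|\E\sum_{x'}|X^{\rm lin}(S;x,x')|^2(\chi(x')-\chi(x))\big|\ge\eta^2/C_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $Y^{\rm lin}=\Psi(s)\circ Z_1\od$, where $\Psi_{xx'}$ solves \eqref{pair} with data $(0,1)$. Restricting $x\ne x'$ to $\supp m$, put
\[
\mathsf N(s)^2=\varsigma^2L^{-1}\max_x\sum_{x'}|\Psi_{xx'}(s)|^2,\qquad S_0=\Lambda^{-1}\log(1/\varsigma).
\]
Consider the pairs in $\mathsf P\times\mathsf P$ within $S_0^{-3}$ of a pair attaining $\Lambda$. On $[0,2S_0]$, their equation is an $O(S_0^{-2})$ perturbation of the maximizing one. Together with Lemma \ref{prop}, this gives
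\[
S_0^{-3/2}\w(s)\lesssim\mathsf N(s)\le C_\theta e^{\theta s}\w(s).
\]
Let $S$ be the first time at which $\mathsf N=\eta$. Then $S\sim S_0$ with ratio tending to $1$, and $\w(S)\lesssim S_0^{3/2}$.

Fix a small $\theta_1$. Call a pair \emph{good} if $|\omega(s)|\le\theta_1$ on $[0,2S_0]$ and $\Lambda(0,c)\ge\Lambda-\theta_1$. Good pairs are close to the set of maximizers. Their equation is within $\theta_1$ of one with eigenvalues $\pm\sqrt{ic}$, and $(0,1)$ has components of equal modulus along the two eigenvectors. The cone in which the growing component dominates is invariant. Hence
\[
|\Psi(s)|\lesssim e^{-\frac34\Lambda(S-s)}|\Psi(S)|,
\]
and the $X$ component of $\Psi(S)$ is comparable to $|\Psi(S)|$.

If a pair is not good, then either $\Lambda(0,c)<\Lambda-\theta_1$, or the affine function $\omega$ has $|\omega|\ge\theta_1/20$ on half of $[0,S_0/2]$. By \eqref{scalar}, there is $\theta_0>0$, independent of small $\theta$, with
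\[
|\Psi(s)|\le C_\theta e^{(\Lambda+\theta)s-\theta_0S_0}\qquad\text{for }s\ge S_0/2 .
\]
Taking $\theta\ll\theta_0$, these pairs contribute $o(e^{-\Lambda(S-s)})$ to $\mathsf N(s)$. For $s\le S_0/2$ we use the upper bound on $\mathsf N$. Altogether $\mathsf N(s)\lesssim\eta\,e^{-\frac34\Lambda(S-s)}$.

To prove (i), note that $|DZ_1|_2\le2\varsigma L^{-1/2}\|g\|_{(1)}$. By (G1) and (G2), $\|g\|_{(1)}$ is bounded in $L^p$ uniformly for $p\le L$. The same inequalities then reduce $Y^{\rm lin}(s)$ to $\varsigma L^{-1/2}\Psi\circ\widetilde M$, with $\widetilde M$ a standard Gaussian matrix.

By \cite[Theorem 3.1]{BvH} and Gaussian concentration, the $L^p$ norm of $|\Psi\circ\widetilde M|$ is at most a constant times the largest $\ell^2$ norm of a row or column of $\Psi$, plus $C\sqrt{p+\log L}\max|\Psi|$. Take $p=\log^2L$. The last term is negligible, and Markov's inequality gives (i) at integer times. Lemma \ref{prop} covers the times in between.

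For (ii), take the row $x$ attaining $\mathsf N(S)$. For good pairs, $\E|Z_1(x,x')|^2\gtrsim\varsigma^2L^{-1}$. By Proposition \ref{data}(ii), $\chi$ vanishes at one point of a good pair and is bounded below at the other. So $\chi(x')-\chi(x)$ is bounded away from zero, with a sign depending only on $x$. The other pairs contribute $o(1)$.
\end{proof}

\subsection{The nonlinear solution}
Let $Z^0=(Z_1\od,0,\dots,0)$. Let $V^0$ solve \eqref{red} with $V(0)=I$, $r(0)=Z^0$ and $\dd(0)=0$. Equivalently, $\cM(V^0)=0$, where
\[
\cM_j(V)=\dot V_j-i\kappa^{-1}[V_j,m_j]-i\cQ\Big(V_j,\,Z^0_j+\int_0^s\cC_j(V)\Big).
\]
The solution is unitary, hence global. Moreover $V_j^0=I$ for $j\ge2$, since $\cC_j(V)$ is diagonal when $V_j=I$.

Put $Y=(V^0_1-I,\,r_1-s\mu_1,\,\dd_1-s\mu_1)$. By \eqref{Cbound}, $Y$ solves the linearized system with a source $O(|Y|^2)$. Apply Lemma \ref{prop} with $\theta=\Lambda/4$, and note that $\frac54\Lambda<2\cdot\frac34\Lambda$. On the event of Lemma \ref{linear}(i), a continuity argument gives, for $\eta$ small,
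\begin{equation}\label{nonlin}
|Y(s)|\lesssim\eta\,e^{-\frac34\Lambda(S-s)},\qquad|Y(S)-Y^{\rm lin}(S)|\lesssim\eta^2 .
\end{equation}
We fix $\eta$ so small that the $O(\eta^3)$ term in Section \ref{s:proof} is at most $\eta^2/2C_1$.

Since $\int|Y|\lesssim1$, Gronwall's lemma gives $|Y(s)|\le C_\theta e^{(\Lambda+\theta)s}|Z_1|$ on this event. Off the event $Y$ is polynomially bounded. As $|Z_j|\prec\varsigma$ by (G1), we get $\sup|Y|/\w\prec1$.

Next, the computation in Lemma \ref{frame} gives $\dot V_1^0=ihV_1^0$, where $h(0)=Z_1\od$ and
\[
\dot h=i[h,\kappa^{-1}m_1+\dd_1]+\big(V_1^0\cC_1(V^0)V_1^{0*}\big)\od .
\]
The first term is isometric and the second is $O(|Y|)$. Hence $\dot V^0\prec\w$ and $\ddot V^0\prec\kappa^{-1}\w$. By (T2), (T3) and the equation, $V^0-I$ has weighted $\cV$-size $1$ in $|\cdot|$.

\subsection{Inverting the linearization}
Let $\cL=\partial_V\cM(V^0)$, and let $\cG$ be its inverse with zero initial data. Because $\cQ(I,\cdot)$ vanishes on diagonal matrices, $\cL$ is block triangular. Its only off-diagonal blocks are $\cL_{1j}$, $j\ge2$, and each of their terms contains a factor $V_1^0-I$.

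We say that $f$ has \emph{$\cY$-size} $\sigma$ if $f=f_1+\dot f_2$, where $f_2(0)=0$ and $f_1$, $\kappa^{-3/2}f_2$ have $\cA$-size $\sigma$.

\begin{lemma}\label{inverse}
In $|\cdot|$ and in $|\cdot|_2$, $\cG$ maps weighted $\cY$-size $\sigma$ to weighted $\cV$-size $\sigma$. For the blocks $j\ge2$ this also holds without weights.
\end{lemma}

\begin{proof}
It suffices to treat a diagonal block. Written as a system for $(X,\delta r,\delta\dd)$, it differs from that of Lemma \ref{prop} by terms whose norms have integral $O(1)$, by \eqref{nonlin}. So on the event of Lemma \ref{linear}(i) it obeys the same bound. Off that event it grows at most like $e^{CS}=L^{O(1)}$, because the terms $i\kappa^{-1}[X,m]+i(Xr-\dd X)$ generate isometries. Thus $\sup|X|/\w$ is controlled by the corresponding norms of the data and the source, with a factor $\prec1$.

The equation has the form
\[
\dot X=i\kappa^{-1}[X,m]+A(s)X+\sum B(s)\int_0^sC(s')X(s')\,ds'+f,
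\]
where $A,B,C$ are operators whose $C^1$ norms and $\cA$-sizes are $\prec1$. Let $f=\w e^{i\nu s}F$ with $F$ constant. Then $X'=(\partial_s-\Lambda-i\nu)X$ solves the same equation, with data $f(0)$ and a source obtained by differentiating $A,B,C$. Hence $e^{-i\nu s}X/\w$ and its derivative are $\prec|F|$, and its second derivative is $\prec(\kappa^{-1}+|\nu|)|F|$.

By (T1) and (T2), $\cG$ preserves weighted $\cA$-sizes. The equation then bounds $\kappa\dot X$, and (T3) gives the $\cV$-size. If $f=\dot f_2$, then $X-f_2$ solves the equation with a source of weighted $\cA$-size $\kappa^{-1}\kappa^{3/2}\sigma$, while $f_2$ has weighted $\cV$-size $\sigma$. For $j\ge2$ we have $\Lambda_j=0$, and the same proof works with $\w$ replaced by $1$.
\end{proof}

In particular $DV^0=\cG(iV^0DZ^0)$ has weighted $\cV$-size $L^{-1/2}$. So $V^0$ satisfies \eqref{H}.

\section{Construction of solutions}\label{s:constr}

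\subsection{The approximate solution}
Write $\cR=(\cR_1,\dots,\cR_d)$ and put
\begin{align*}
\cF(V)&=\cL(V-V^0)-\cR(V)\\
&=\big[\cL(V-V^0)-\cM(V)\big]+i\cQ(V,Z-Z^0+E)+i\cO .
\end{align*}
We iterate the map $V\mapsto V^+=V^0+\cG\cF(V)$, starting from $V^0$, in the convex class of frames satisfying \eqref{H} and
\begin{equation}\tag{H$'$}\label{H2}
V-V^0\text{ has $\cV$-size $\kappa^{1/2}$ in }|\cdot| .
\end{equation}

\begin{lemma}\label{contr}
Assume \eqref{H} and \eqref{H2}.
\begin{enumerate}[(i),leftmargin=*]
\item In $|\cdot|$, $\cF$ has weighted $\cY$-size $1$, and $\cF_1$ has weighted $\cY$-size $\kappa^{1/2}$.
\item In $|\cdot|_2$, $\partial_V\cF$ maps $\cV$-size $1$ to $\cY$-size $\kappa^{1/2}$, with or without weights. Also $\partial_g\cR$ has weighted $\cY$-size $L^{-1/2}$.
\item If $V_j=I$ for some $j\ge2$, then $\cF_j$ has $\cY$-size $\kappa^{-1}L^{-3}$ in $|\cdot|_2$.
\end{enumerate}
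\end{lemma}

\begin{proof}
The bracket in $\cF$ is at least quadratic in $V-V^0$. One factor carries the weight, and another gives $\kappa^{1/2}$. By \eqref{Cbound} there is no loss unless three coordinates are not free, and in that case \eqref{H} provides an extra factor $\kappa^{-1}L^{-3}$.

Each term of $\cQ(V_j,E_j)-E_j\od$ contains a factor $V_j-I$. So Proposition \ref{coll} gives the bounds on $\cQ(V,E)$ and its derivatives. The terms $\cQ(V_1,Z_1\dg)=[V_1-I,Z_1\dg]$ and $\cQ(V_j,Z_j)$, $j\ge2$, are controlled by $|Z|\prec\varsigma$ and $|DZ|_2\prec\varsigma L^{-1/2}$.

It remains to treat $\cO$. We have $P_j=V_j\big(m_j+\kappa(Z_j+\int\cC_j+E_j)\big)V_j^*$, and $\kappa E$ has $\cV$-size at most $\kappa^{-1/2}$ times the $\cA$-size of $E$. Hence $P\od$ is admissible of weighted $\cV$-size $1$, and $\partial_VP$ preserves $\cV$-sizes in $|\cdot|_2$. Moreover
\[
\cH_jP=\sum_{0<|n|\lesssim L^2}e^{in\varpi s}\cH^nP,\qquad\varpi=2\pi\beta_j\kappa^{-3}.
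\]
By the divisor bound, $\cH^nP$ is a sum of $O(L^\epsilon)$ shifted diagonals of $P\od$.

Consider $\kappa^{-1}(\cH_jP_j)V_j$, with inputs of total frequency $\nu$. The terms with $|\nu+n\varpi|\ge\varpi/2$ have a primitive of $\cA$-size $\kappa^{-1}\varpi^{-1}\lesssim\kappa^2$. At most one other term exists, and only when $\mathfrak m(\nu)=\kappa^{-3/2}$. In both cases the $\cY$-size is $\kappa^{1/2}$ times the $\cV$-size of the inputs.

In the second term of $\cO$, each entry of $[\cH^nP,P]\dg$ is a sum of $O(L^\epsilon)$ products of two off-diagonal entries of $P$. One of these is $\prec L^{-1/2}$, by \eqref{deloc}. The time integral makes the sum over $n$ logarithmic. This term thus gains $\kappa^{-2}L^{-1/2}\le\kappa^{1/2}$. The same estimates apply to the derivatives, and (i) and (ii) follow.

In case (iii), $\cF_j=ir_j\od+i\cO_j$ and $P_j\od=\kappa r_j\od$. By the last assertion of Proposition \ref{trees}, $r_j\od$ has $\cA$-size $\kappa^{-1}L^{(3-d)/2}\le\kappa^{-1}L^{-3}$ in $|\cdot|_2$. The bound on $\cO$ just proved finishes the proof.
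\end{proof}

We check that $V^+$ is in the class. All the operations commute with the symmetries, so $V^+$ is neutral. Lemmas \ref{inverse} and \ref{contr}(i) bound its weighted size in $|\cdot|$. For $j\ge2$, apply (iii) with $V_j$ replaced by $I$, and then (ii) along the segment from $I$ to $V_j$. This gives the second part of \eqref{H}. Consequently $\cL_{1j}(V_j^+-I)$ has weighted size $\kappa^{-1}L^{-3}$, and (i) gives \eqref{H2}. Finally, differentiating $\cL(V^+-V)=-\cR(V)$ gives
\[
\cL\,DV^+=\partial_V\cF[DV]-\partial_g\cR-(D\cL)(V^+-V).
\]
The right side has weighted $\cY$-size $L^{-1/2}$, since $D\cL$ is linear in $DV^0$ and $DZ$. So \eqref{H} holds.

By (ii), successive differences of iterates decrease by $\kappa^{1/2}$ in the weighted $\cV$-size with $|\cdot|_2$. Also $\cR(V^+)=\cF(V)-\cF(V^+)$, and $\cF$ is Lipschitz in the uniform norm, with a constant polynomial in $L$ and $\|g\|_{\ell^2}$.

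Given $A$, choose $K$ with $\kappa^{K/2}\le L^{-A}$, and then iterate until $\cR\prec L^{-A}$. The residual $\cR_0$ consists of trees with more than $K$ vertices. From now on $V$ is the last iterate, and exponents $C$ depend only on $d$. By Lemma \ref{frame}, $a^{\rm app}=Vb$ solves \eqref{aeq} with error $\prec L^{C-A}$. By Lemma \ref{iterates} and \eqref{H2},
\begin{equation}\label{close}
\sup_s\|a^{\rm app}-V^0g\|_{(1)}\prec\kappa^{1/2}.
\end{equation}
Proposition \ref{trees}(i), with $\Phi$ the evaluation on a fine space-time grid, gives
\begin{equation}\label{sup}
\sup_{s,x}\Big|N^{-1/2}\sum_ka_k^{\rm app}\e(k\cdot x+tQ(k))\Big|\prec1 .
\end{equation}

We now justify the cut to $J$. The matrix $V_1^0-I$ is supported in a square $[-R_0,R_0]^2$ depending only on $\phi$. If $V$ has bandwidth $R'$, then the support of $b$ and the bandwidth of $\cF(V)$ are bounded in terms of $R'$ and $K$. The coefficients of $\cL$ are diagonal outside the square, so $\cG$ preserves the matrices supported in
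\[
\{|x-x'|\le R'\}\cup[-R'-R_0,R'+R_0]^2 .
\]
After finitely many steps, here and in the next proof, all bandwidths and all supports of vectors are thus bounded independently of $R$. We choose $R$ last, much larger than these bounds. The cut then has no effect on $\rho_j(b)$, $P_j$ or $(\cH_jP_j)a^{\rm app}$, nor on their variations.

\subsection{The exact solution}
\begin{lemma}\label{stable}
Let $U(s,s')$ be the propagator of \eqref{aeq} linearized at $a^{\rm app}$, on all of $\ell^2(\Z_L^d)$. If $A$ is large, then with overwhelming probability
\[
\mathcal K:=\sup_{0\le s'\le s\le S}\|U(s,s')\|\le L^C .
\]
\end{lemma}

\begin{proof}
By \eqref{sup} the generator has norm at most $L^C$, so $\mathcal K$ is finite. Let $\Pi$ project onto $|k|>R_1$, where the constant $R_1$ is much larger than the support of $a^{\rm app}$.

\smallskip\noindent\underline{Low frequencies.}
Let $s_0\in L^{-A}\Z\cap[0,S]$, and let $z_0=(1-\Pi)z_0$ be a unit vector. Let $\psi(s)$ be a smooth step rising from $0$ to $1$ on $[s_0,s_0+L^{-A}]$. We vary the leaves in the direction $\psi(s)V(s_0)^*z_0$. By (T2), $\psi$ has $\cB$-size $1$. The proof of Lemma \ref{contr}(ii) therefore shows that the resulting variation $\delta\cR$ has weighted $\cY$-size at most $L^C$, as a linear map of $z_0$.

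Iterate $X\mapsto\cG(\partial_V\cF[X]-\delta\cR)$ finitely many times, starting from $0$. This yields $X\prec L^C$ with $\partial_V\cR[X]+\delta\cR\prec L^{-A}$. The variation of $\cR_0$ is $\dot\psi V(s_0)^*z_0$ plus trees with more than $K$ vertices. By Lemma \ref{frame}, the variation $z$ of $Vb$ solves the linearized equation with source
\[
\dot\psi\,V(s)V(s_0)^*z_0+O(L^{C-A}).
\]
It vanishes for $s\le s_0$, and $\|z\|_{\ell^2}\le L^C$. These bounds hold for all $s_0$ with overwhelming probability. On the support of $\dot\psi$, both $V$ and $U$ change by a relative amount $O(L^{C-A})$. Duhamel's formula now gives
\[
\|U(s,s')(1-\Pi)\|\le L^C+\mathcal KL^{C-A}.
\]

\noindent\underline{High frequencies.}
Let $z=\Pi z$ solve the linearized equation compressed by $\Pi$. Only the term that is antilinear in $z$ changes the norm. Writing $a=a^{\rm app}$, we have $\partial_s\|z\|^2=-2\alpha t_0\operatorname{Im}\mathcal I(t)$, where
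\[
\mathcal I(t')=N^{-1}\sum\e(-t'\Omega)\,a(k+p)a(k+q)\,\overline{z(k+p+q)z(k)} .
\]
In this sum $\Omega\ge1$. Choose $F$, integrable against every polynomial, whose Fourier transform is $i/(2\pi\Omega)$ for $\Omega\ge1$. Put $\mathcal I^\sharp=\int F(\ell)\mathcal I(t+\ell)\,d\ell$.

On bounded frequencies, the free flow over a time $\ell$ has norm $\lesssim\langle\ell\rangle^C$ on $L^\infty$. By \eqref{sup}, $|\mathcal I^\sharp|\le L^\epsilon\|z\|^2$. In $\partial_s\mathcal I^\sharp$, the derivative of the phase gives $t_0\mathcal I$, and those of $a$ and $z$ give $O(\alpha t_0L^\epsilon\|z\|^2)$. Therefore
\[
\partial_s\big(\|z\|^2+2\alpha\operatorname{Im}\mathcal I^\sharp\big)=O(\kappa L^\epsilon)\|z\|^2,
\]
and the compressed propagator is bounded.

This solution solves the full linearized equation up to a low frequency source of size $L^C$. The low frequency bound then gives $\mathcal K\le L^C+\mathcal KL^{C-A}$, which proves the lemma.
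\end{proof}

Fix an integer $\sigma>d/2$. A spatial derivative of a solution of the linearized equation solves the same equation, with a source of lower order and polynomial size. By induction, $U$ has norm at most $L^C$ on $H^\sigma$ as well. Hence the difference $z=a-a^{\rm app}$ satisfies
\[
\sup\|z\|_{H^\sigma}\le L^C\big(L^{-A}+\sup\|z\|_{H^\sigma}^2+\sup\|z\|_{H^\sigma}^3\big)
\]
as long as the solution exists. Take $A$ large. Local well-posedness, persistence of regularity and a continuity argument show that, on an event $\mathcal E$ of overwhelming probability, the solution is smooth on $[0,S]$ and
\begin{equation}\label{exact}
\sup_s\|a-a^{\rm app}\|_{\ell^2}\le L^{-1}.
\end{equation}

\section{Proof of the main theorem}\label{s:proof}
Let $t_*=t_0S$. Since $\log(1/\varsigma)=\frac12(d-1-\gamma)\log L$, this is the time stated in Theorem \ref{general}.

The functions $m$ and $\zeta$ are linearly independent. So there is $f\in C_c^\infty(\R^{d-1})$ with $\int f(y)\phi(x,y)\,dy=\delta\chi(x)$ for all $x$. By (G1) and (G2), $|\Tr_1(fgg^*)-\delta\chi|\prec L^{1-d/2}$. The rotation $V^0$ acts only on the first coordinate. Hence \eqref{close} and \eqref{exact} give, for every $x$,
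\[
L^{1-d}\sum_yf(y)\Big(\E\big[\mathbf 1_{\mathcal E}|a_{(x,y)}(t_*)|^2\big]-\phi(x,y)\Big)
=\delta\,\E\big[(V_1^0\chi V_1^{0*})(x,x)-\chi(x)\big]+o(1).
\]
By unitarity and \eqref{nonlin}, the last expectation equals
\begin{multline*}
\E\sum_{x'}|V_1^0(S;x,x')|^2\big(\chi(x')-\chi(x)\big)\\
=\E\sum_{x'}|X^{\rm lin}(S;x,x')|^2\big(\chi(x')-\chi(x)\big)+O(\eta^3).
\end{multline*}
For the $x$ of Lemma \ref{linear}(ii), its modulus is at least $\eta^2/2C_1$. This proves Theorem \ref{general}. Since $f$ is bounded and compactly supported, Theorem \ref{main} follows. \qed

\section{Number theoretic results}\label{s:nt}
These estimates are close to those in \cite[\S8]{BGHS} and \cite{DH1,CG2}. We include the proofs. For almost every $\beta$, every nonzero $n\in\Z^d$ with $r$ nonzero entries satisfies
\begin{equation}\label{dioph}
|\beta\cdot n|\gtrsim_\epsilon|n|^{-(r-1)-\epsilon},
\end{equation}
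by the Borel--Cantelli lemma. Below, $p$ and $q$ range over a bounded subset of $\Z_L^d$.

\begin{lemma}\label{count}
Assume \eqref{dioph} and $L^2\le t_0\le L^4\le N$. Uniformly in $\nu$, the inequality $|t_0\Omega(p,q)-\nu|\le1$ has $\prec N^2/t_0$ solutions $(p,q)$. For each fixed $p$, it has $\prec N/\sqrt{t_0}$ solutions $q$ with $\vartheta(p,q)\ne0$.
\end{lemma}

\begin{proof}
Rescale $p$ and $q$ to integer vectors of length $O(L)$, and let $\delta=L^2/t_0$. The condition confines $\beta\cdot n$ to an interval of length $\delta$, where $n_j=p_jq_j$. By \eqref{dioph}, there are $\prec1+\delta L^{2(r-1)}$ such vectors $n$ with $r$ nonzero entries. By the divisor bound, each arises from $\prec L^{d-r}$ pairs. Summing over $r$ gives $N+N^2/t_0$, which is the first claim.

If $p\in\mathbb A$, then $\vartheta\ne0$ forces $q\in\mathbb A$, which leaves $O(L)$ choices. Otherwise we may assume $p_1p_2\ne0$ and fix $q_3,\dots,q_d$. Differences of solutions lie in the symmetric convex set
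\[
\{v\in\R^2:\ |v|\lesssim L,\ |\beta_1p_1v_1+\beta_2p_2v_2|\le\delta\},
\]
whose area is $O(L\delta)$. If its lattice points are not collinear, there are $O(L\delta)$ of them. If they are, they are the multiples $kv^0$ of one lattice vector. Then $|k|\lesssim L/|v^0|$, and \eqref{dioph} gives $|k|\prec\delta L|v^0|$. Multiplying these bounds gives $|k|\prec L\sqrt\delta$. In both cases the count is $\prec1+L\sqrt\delta\lesssim L^2/\sqrt{t_0}$.
\end{proof}

Summation by parts in $q$ shows that, for a smooth compactly supported weight $W$ on $\R^2$,
\[
\Big|L^{-2}\sum_{p,q\in\Z_L}W(p,q)\,\e(-2vpq)\Big|\lesssim\mathsf S_L(v):=L^{-1}\sum_{|p|\lesssim1}\big\langle L\|2vp/L\|\big\rangle^{-2},
\]
where $\|\cdot\|$ is the distance to $\Z$.

\begin{lemma}\label{weyl}
If $0\le v\le2L^{1/2}$, then $\mathsf S_L(v)\lesssim\langle v\rangle^{-1}$. If $d\ge9$, then for almost every $\beta$, all large integers $L$, and every set $\mathcal J$ of $d-2$ coordinates,
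\[
\int_{L^{1/2}}^{L^3}\prod_{i\in\mathcal J}\mathsf S_L(\beta_i\ell)\,d\ell\le L^{-1}.
\]
\end{lemma}

\begin{proof}
In the first range $L\|2vp/L\|=2v|p|$, and the bound is immediate. For the second claim, we have
\[
\int_1^2\big\langle L\|2\beta\ell p/L\|\big\rangle^{-2}d\beta\lesssim\langle\ell p\rangle^{-2}+L^{-1}.
\]
This is clear if $\ell|p|\le L/8$. Otherwise the argument of $\|\cdot\|$ sweeps an interval of length at least $1/4$, and the integral is $O(L^{-1})$. Summing over $p$ gives $\int_1^2\mathsf S_L(\beta\ell)\,d\beta\lesssim\ell^{-1}+L^{-1}$.

The average over $\beta$ of the integral in the statement is therefore $\lesssim L^{(3-d)/2}+L^{5-d}\lesssim L^{-3}$. Markov's inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

\end{document}
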